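# Pure Artin groups of type D are not CAT(0) in large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Noncrossing partitions give each Artin group of finite type a piecewise Euclidean classifying space. In type D this space fails to be nonpositively curved. We show that in large rank the failure cannot be repaired by changing the space, even after passing to the pure Artin group: for all large $n$, the fundamental group of the complement of the $D_n$ reflection arrangement is not CAT(0). The main step is a rigidity theorem. Any geometric action must reproduce, on some parabolic subgroup of type $D_4$, the angles of the noncrossing partition complex.

## 1. Introduction

One of the two motivations for Reading and Speyer's work on sortable elements [RS] is the study of Artin groups through noncrossing partitions. A central geometric aim of that program is nonpositive curvature. A group is **CAT(0)** if it acts **geometrically** (properly and cocompactly, by isometries) on a CAT(0) space.

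Brady and McCammond [BM] put the orthoscheme metric on the noncrossing partition complex. They found that it is CAT(0) in types $A_4$ and $B_4$, but not in type $D_4$. This leaves two ways out. One can look for a different space, or one can give up the symmetry of the Coxeter group and ask only for an action of the pure Artin group. We show that both fail in large rank.

### 1.1. Summary of results

**Theorem 1.1.** *For all sufficiently large $n$, the pure Artin group*
$$P(D_n)=\pi_1\{z\in\mathbb C^n: z_i\neq\pm z_j\text{ for }i\ne j\}$$
*is not CAT(0). Hence no group containing it with finite index is CAT(0).*

No assumption is made on the dimension or cell structure of the space. In particular, the CAT(0) conjecture fails for Artin groups of finite type and for complements of complexified simplicial arrangements.

A geometric action assigns inner products to commuting twists. For the pure group these numbers have no symmetry, so the number of unknowns grows with $n$. Section 2 establishes a multiplicative identity among them, and Section 3 solves it. Section 4 turns pentagons and hexagons at infinity into inequalities. Section 5 shows that these force the orthoscheme values on some $D_4$ subgroup, and Section 6 shows that those values cannot occur.

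### 1.2. Future directions

The proof uses Ramsey's theorem, and we do not compute a bound on $n$. It does not treat arbitrary subgroups of finite index, and it does not decide whether braid groups are CAT(0).

### 1.3. Relation to previous results

Braid groups on at most seven strands are CAT(0) [BM, HKS, Je]. An Artin group on 116 generators that is not CAT(0) was recently constructed in [OA].

Combining translation lengths with relations among Dehn twists goes back to Kapovich and Leeb [KL] and Bridson [Br]. Angle obstructions for Artin groups acting on two-dimensional spaces are due to Brady and Crisp [BC]. Crisp and Paoluzzi [CP] proved rigidity results for two-dimensional actions of the four-strand braid group modulo its center. The triangle in Section 6 is modeled on the short loop of [BM]. From [RS] we take the motivation only.

## Part I: Translation forms

## 2. Twists and CAT(0) spaces

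In this section we fix notation and prove the two geometric lemmas used throughout. Let $W$ be the Coxeter group of type $D_n$ with $n\ge5$, let $A$ be its Artin group, and let $P$ be the kernel of $A\to W$.

### 2.1. Twists

A **parabolic subgroup** of $A$ is a conjugate of a standard subgroup $A_J$. The **twist** of an irreducible parabolic subgroup $U$ is the square $t_U\in P$ of its Garside element. It is a product of twists of rank-one parabolic subgroups of $U$, one for each reflection in the image of $U$. Inside a parabolic subgroup of type A, twists are Dehn twists in a punctured disc.

A **nested family** is a conjugate of a set of subgroups $A_J$, where the $J$ are connected and any two are either nested, or disjoint and nonadjacent. A maximal nested family has $n$ members.

The group $H_1(P)$ is free on the reflections, and every connected $J$ is the support of a reflection. So the twists of distinct standard irreducible subgroups are linearly independent in $H_1(P)$. In particular, the twists of a nested family are a basis of a free abelian group.

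Parabolic subgroups with the same image in $W$ are conjugate under $P$. Indeed, suppose $hA_Ih^{-1}$ and $A_J$ have the same image. The shortest element of $W_J\bar h$ conjugates $I$ to $J$, and its positive lift conjugates $A_I$ to $A_J$. Thus $h$ differs by an element of $P$ from an element conjugating $A_I$ to $A_J$.

### 2.2. Geometric actions

Suppose $P$ acts geometrically on a CAT(0) space $X$. Boundaries carry the angular metric, which is CAT(1). Thus local geodesics of length at most $\pi$ are geodesics, and closed local geodesics have length at least $2\pi$. We use the following facts.

**(F1)** If $\Lambda\le P$ is free abelian of rank $r$, then $\operatorname{Min}(\Lambda)=Y_\Lambda\times\mathbb R^r$, with $\Lambda$ acting as a lattice of translations. So commuting elements have an inner product. For fixed $h$, the map $\langle\,\cdot\,,h\rangle$ is a homomorphism on the centralizer $C(h)$. See [BH, II.6, II.7].

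**(F2)** The centralizer of a finite set acts cocompactly on the set of points that each of its elements moves by at most a given amount. The group $C(\Lambda)/\Lambda$ acts geometrically on $Y_\Lambda$. See [Ru] and [BH, II.6].

**(F3)** The dimension of $\partial Y_\Lambda$ is at most $n-1-r$.

To see (F3), note that $P$ has cohomological dimension $n$ [De, Sal]. So $X$ has no flat of dimension greater than $n$ [Sau], and $\dim\partial X\le n-1$ by [Kl, Theorem C]. Finally, $\partial X$ contains the join of $\partial Y_\Lambda$ with $S^{r-1}$.

Inner products for the action on $Y_\Lambda$ are obtained by projecting orthogonally to $\Lambda$. We call them inner products **modulo** $\Lambda$. A hyperbolic isometry $t$ has endpoints $t^+$ and $t^-$.

For $U$ and $V$ in a common nested family, let $g(U,V)$ be the inner product of $t_U$ and $t_V$ modulo $t_A$. We call $g$ the **translation form**. By Section 2.1, applied to $U\times V$ or successively to $V$ and $U\le V$, it depends only on the images of $U$ and $V$ in $W$.

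**Lemma 2.1.** *Let $\Lambda$ have rank $n-2$. Let $t_1,t_2,\dots$ be a sequence such that each $\langle\Lambda,t_i,t_{i+1}\rangle$ is free abelian of rank $n$ and contains no nontrivial power of $t_{i-1}$. For any choice of signs, the path through $t_1^\pm,t_2^\pm,\dots$ is a local geodesic in $\partial Y_\Lambda$.*

*Proof.* The boundary of $\operatorname{Min}(t_i)\subseteq Y_\Lambda$ is the suspension of $\partial Y_{\langle\Lambda,t_i\rangle}$, which is discrete by (F3). The two arcs at $t_i^\pm$ follow the meridians given by endpoints of $t_{i-1}$ and $t_{i+1}$. If these endpoints coincided, properness would make nontrivial powers of $t_{i-1}$ and $t_{i+1}$ agree modulo $\langle\Lambda,t_i\rangle$. So the meridians are distinct, and the angle between them is $\pi$. ∎

**Lemma 2.2.** *Let $U,K,V$ be proper members of a nested family, with $U\subsetneq K$ and $V\not\subseteq K$. Then*
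$$g(U,V)\,g(K,K)=g(U,K)\,g(K,V).\tag{M}$$

*Proof.* Extend the family to a maximal one, which we may take to be standard. Each proper member can be exchanged for exactly one other standard subgroup. Let $U'$ and $V'$ be the replacements for $U$ and $V$. Since $K$ separates $U$ from $V$, the two exchanges are independent.

Let $\Lambda$ be generated by the other $n-2$ twists. By independence in $H_1(P)$, Lemma 2.1 applies to the cycle $t_U,t_V,t_{U'},t_{V'}$. Write its four angles as $\pi/2-\phi_i$. Varying the endpoints gives $\sum\pm\phi_i\le0$ for every pattern with an even number of minus signs. Hence every $\phi_i$ is zero.

Thus the inverse Gram matrix of the family vanishes between members strictly inside $K$ and members not inside $K$. Equivalently, these two sets of twists are orthogonal modulo $t_K$ and $t_A$. ∎

## 3. Solving the multiplicative identity

From here through Section 5, suppose that $P(D_n)$ acts geometrically for infinitely many $n$, and fix one action for each.

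Call $I\subseteq\{\pm1,\dots,\pm n\}$ **admissible** if it contains no opposite pair. Put $e_{-i}=-e_i$. If $|I|\ge2$, the roots $e_a-e_b$ with $a,b\in I$ define a parabolic subgroup of type A. The sets $I$ and $-I$ define the same subgroup. Thus $g(I,J)$ is defined when $I$ and $J$ are nested, or disjoint with admissible union. The letter $x$ denotes an admissible pair.

By (F1) and the lantern relation, for $I\subseteq K$ and $x\subseteq K$ we have
$$g(I,K)=\sum_{x\subseteq I}g(x,K),\tag{L1}$$
$$g(x,K)=g(x,x)+\sum_{a\in K\setminus x}\big(g(x,x\cup a)-g(x,x)\big)+\sum_{x'\subseteq K\setminus x}g(x,x').\tag{L2}$$
Identity (L1), read as a sum over reflections, holds for all irreducible parabolic subgroups. Identity (L2) also holds in subgroups of type $D_3=A_3$.

We now pass to a limit. Ramsey's theorem and compactness give an elementary extension $\mathbb K$ of $\mathbb R$, with its elementary functions, and a $\mathbb K$-valued form $g$ whose indices range over a copy of $\mathbb Q$. It has two properties.

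* A first-order relation among values of $g$ holds if it holds for all increasing tuples of indices and all our large $n$.
* The form is **indiscernible**: whether such a relation holds depends only on the order type and signs of the indices.

We write $o(1)$ for an infinitesimal, $a\sim b$ for $a/b=1+o(1)$, and $a\lesssim b$ for $a\le(1+o(1))b$.

**Proposition 3.1.** *After discarding an initial segment of indices, there are nonzero weights $w_x$ and constants $c,m_a,\kappa$ with the following property. Put $w(I)=\sum_{x\subseteq I}w_x$ and $G(I)=c+\sum_{a\in I}m_a$. Then*
$$g(I,J)=\kappa\,w(I)w(J)+\begin{cases}w(I)G(J)&\text{if }I\subseteq J,\\0&\text{if }I\cap J=\emptyset.\end{cases}$$
*Moreover $\rho(I):=w(I)/G(I)$ is positive.*

*Proof.* We first show that $g(x,K)\ne0$ for $x\subseteq K$. Otherwise indiscernibility gives three sets $K_1,K_2,K_3$ with $g(x,K_i)=0$ that share only the indices of $x$. Put $L=K_1\cup K_2$. Applying (M) at $K_1$ gives $g(x,L)=0$. Applying it at $K_3$ gives $g(x,x')=0$ for all $x'\subseteq L\setminus x$. Now (L2) gives $g(x,x)=0$, which is false.

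Fix a pair $x_0$ and keep only later indices. Set $w_x=g(x,L)/g(x_0,L)$ for any admissible $L\supseteq x\cup x_0$. By (M), this is independent of $L$. By (M) and (L1), we have $g(I,K)=w(I)\Gamma(K)$ for $I\subseteq K$, for some function $\Gamma$.

For disjoint $I$ and $J$, identity (M) shows that $g(I,J)/w(I)w(J)$ is unchanged when either set is enlarged or shrunk. Unused indices are always available, so this ratio is a constant $\kappa$.

Put $G=\Gamma-\kappa w$. By (L2), we have $G(K\cup a)-G(K)=G(x\cup a)-G(x)$ for $x\subseteq K$. So this increment depends only on $a$, and $G$ has the stated form.

Finally, for disjoint $I$ and $J$ the vector $t_I/w(I)-t_J/w(J)$ has squared length $G(I)/w(I)+G(J)/w(J)$. Take $J$ to be a copy of $I$. The two terms have the same sign by indiscernibility, so both are positive. ∎

## 4. Five-holed spheres

In this section we derive the inequalities that drive the rigidity theorem.

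Let $K$ be admissible and put $u_I=t_I/G(I)$. Set $\rho=0$ on singletons and on the empty set. Modulo $t_K$, Proposition 3.1 gives
$$\langle u_I,u_J\rangle=\rho(I\cap J)-\rho(I)\rho(J)/\rho(K).$$
If $J=I_1\sqcup I_2\subsetneq K$ and $d=\rho(J)-\rho(I_1)-\rho(I_2)$, then $u_J-u_{I_1}-u_{I_2}$ has squared length $d-d^2/\rho(K)$. Hence $d>0$. We can therefore regard $\rho$ as a measure giving each pair of pants positive mass.

Now partition $K$ into four **holes** $H_1,\dots,H_4$, which may be singletons. For a union $I$ of holes, put
$$r(I)=\rho(I)-\sum_{H_i\subseteq I}\rho(H_i),\qquad N=r(K).$$
Complete the nested family inside the holes and outside $K$. This gives a group $\Lambda$ of rank $n-2$. By (M), modulo $\Lambda$ we have
$$\langle u_I,u_J\rangle=r(I\cap J)-r(I)r(J)/N.$$
Powers of Dehn twists about intersecting curves do not commute. So Lemma 2.1 applies to every embedded cycle in the curve graph of this five-holed sphere.

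**Lemma 4.1.** *Let $\alpha$ be a union of three holes and let $I_1,I_2,I_3$ be the unions of two of them. Put $\nu=r(\alpha)/N$ and $v_j=r(I_j)/r(\alpha)$. The acute angles $\theta_j$ between $u_{I_j}$ and $u_\alpha$ satisfy $\sum\theta_j\ge\pi$. Equivalently,*
$$(1-\nu)S\le1,\qquad\text{where }S=\sum_{i<j}\sqrt{\frac{v_iv_j}{(1-v_i)(1-v_j)}}.\tag{H}$$

*Proof.* Place the three holes on the equator and the other two boundary components at the poles. Draw a meridian through each gap between equatorial holes. The three meridians and the three equatorial arcs determine six curves, which form a hexagon in the curve graph. Each meridian curve encloses the set $\alpha$, so the hexagon has length $2\sum\theta_j$. For the reformulation, use $\cot^2\theta_j=(1-\nu)v_j/(1-v_j)$. ∎

For an ordering of the holes, abbreviate $r(H_1\cup H_2)$ to $r_{12}$, and so on. Put
$$p=r_{123}-r_{12}-r_{23},\qquad q=r_{234}-r_{23}-r_{34},\qquad s=N-r_{123}-r_{234}+r_{23}.$$
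Put also $E=r_{123}-r_{23}$ and $F=r_{234}-r_{23}$. Define
$$k(a,b,p)=\frac{p\,(a+b+p)}{\big(\sqrt{(a+p)(b+p)}+\sqrt{ab}\big)\big(\sqrt{a(a+p)}+\sqrt{b(b+p)}\big)}.$$
Then $k(a,b,p)=-\cot\psi$, where $\psi=\arccos\sqrt{\frac a{a+b+p}}+\arccos\sqrt{\frac b{a+b+p}}$.

**Lemma 4.2.** *For every ordering of the holes,*
$$\frac{s}{\sqrt{(E+s)(F+s)}+\sqrt{EF}}\ \le\ k(r_{12},r_{23},p)\,k(r_{23},r_{34},q).\tag{P}$$

*Proof.* Consider the pentagon $12,123,23,234,34$. Its first four edges are acute. Lay the five vectors out consecutively in a plane, using these four angles. The pentagon has length at least $2\pi$, so the planar inner product of $u_{12}$ and $u_{34}$ is at least the true one.

Lift to $\mathbb R^3$ by $\hat u_I=(u_I,r(I)/\sqrt N)$, with $u_K=0$. The inequality becomes $\langle\hat u_{12},\hat u_{34}\rangle\ge0$.

The vectors $\hat u_{12},\hat u_{123},\hat u_{23}$ are coplanar, and the outer two make the angle $\psi$ belonging to $(r_{12},r_{23},p)$. Likewise $\hat u_{23},\hat u_{234},\hat u_{34}$ give an angle $\psi'$. The dihedral angle along $\hat u_{23}$ is divided in two by $\hat u_K$. It equals
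$$\omega=\arccos\sqrt{\tfrac E{E+F+s}}+\arccos\sqrt{\tfrac F{E+F+s}}.$$
The spherical law of cosines gives $-\cos\omega\le\cot\psi\cot\psi'$, which is (P). ∎

## Part II: Rigidity and the obstruction

## 5. Rigidity

Call $g$ **standard** on a parabolic subgroup of type $D_4$ if there are constants $\lambda>0$ and $\kappa$ such that
$$g(U,V)=\tbinom{i+1}2\Big(\lambda(j+1)+\kappa\tbinom{j+1}2\Big)$$
for all its parabolic subgroups $U\le V$ of types $A_i$ and $A_j$, and $g=\kappa$ on its pairs of distinct commuting reflections. Then $\rho$ is proportional to rank, as it is for the orthoscheme metric.

**Theorem 5.1.** *The limiting form is standard on the $D_4$ subgroup on any four indices. Hence one of the original forms is standard on some $D_4$ subgroup.*

We prove the theorem through three propositions.

**Proposition 5.2.** *The constants $m_a$ are all equal.*

*Proof.* Let $Z$ be the $D_3$ subgroup on three indices. By (M), the ratio $g(x,Z)/w_x$ is constant on each admissible triple $\alpha$ in these indices. Hence it is a single constant $\Gamma(Z)$, which is nonzero by (L1). It follows that $w_{-x}=w_x$, and then that $m_{-a}=m_a$.

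Let $w(Z)$ be the sum of the six weights and put $G(Z)=\Gamma(Z)-\kappa w(Z)$. For $x=\{a,b\}$, write $\bar x=\{a,-b\}$. Identity (L2) in $Z$ reads
$$g(x,\bar x)-\kappa w_xw_{\bar x}=w_x\big(G(Z)+G(x)-2G(\alpha)\big).\tag{1}$$
The left side and the factor in parentheses are symmetric in $x$ and $\bar x$. By indiscernibility there are two cases.

**Case 1: $w_x\ne w_{\bar x}$ for all $x$.** Then $G(x)=2G(\alpha)-G(Z)$ for all $x$ in $Z$. So the three constants $m_i$ agree.

**Case 2: $w_x=w_{\bar x}$ for all $x$.** Now $g$ is invariant under sign changes on $Z$, and all weights have one sign. Work modulo $t_Z$. Let $x_1,x_2,x_3$ be the positive pairs, and let $\ell_j$ and $\ell$ be the lengths of $t_{x_j}$ and $t_\alpha$. Write the angle between $t_{x_j}$ and $t_\alpha$ as $\pi/2-\phi_j$, numbered so that $\phi_1\ge\phi_2\ge\phi_3>0$. Let $\delta_j$ be the angle between $t_{x_j}$ and $t_{\bar x_j}$.

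The lantern relations give $\ell=\sum\ell_j\sin\phi_j$ and $\ell_j(1-\cos\delta_j)=2\ell\sin\phi_j$. The hexagon gives $\sum\phi_j\le\pi/2$. The pentagons give $\delta_j\ge2(\phi_j+\phi_i)$ for $i\neq j$.

Put $f(\phi)=\sin\phi/\sin(\phi_1+\phi)$, an increasing function, and put $b=2\sin\phi_1\cot(\phi_1+\phi_2)$. Then
$$1=\sum_j\frac{2\sin^2\phi_j}{1-\cos\delta_j}\le\frac{\sin^2\phi_1+\sin^2\phi_2}{\sin^2(\phi_1+\phi_2)}+f(\phi_3)^2=1-b\,f(\phi_2)+f(\phi_3)^2.\tag{2}$$

If $2\phi_1+\phi_3<\pi/2$, then
$$b-f(\phi_3)\ge\frac{\cos2\phi_1}{\cos\phi_1}-f(\phi_3)=\frac{\tan\phi_1\cos(2\phi_1+\phi_3)}{\sin(\phi_1+\phi_3)}>0,$$
contradicting (2). Otherwise
$$b\ge2\sin\phi_1\tan\phi_3=f(\phi_3)\Big(1-\frac{\cos(2\phi_1+\phi_3)}{\cos\phi_3}\Big)\ge f(\phi_3).$$
So equality holds throughout. This gives $\phi_j=\pi/6$ and $\delta_j=2\pi/3$ for all $j$, and the $\ell_j$ are equal. Hence the $w_{x_j}$ are equal, and then so are the $G(x_j)$. ∎

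Thus $G(I)$ depends only on $|I|$. Rescale $w$ so that
$$G(I)=1+(|I|-2)\mu.$$
Since $\rho>0$, all weights and all values of $G$ are positive. So $\mu$ is positive or infinitesimal. For three singleton holes we have
$$v_1+v_2+v_3=1+\mu,\tag{3}$$
and hence $\mu<2$.

**Proposition 5.3.** *Any two positive pairs $x,x'$ satisfy $w_x\sim w_{x'}$.*

We separate out one step of the proof.

**Lemma 5.4.** *There are no hole $H$, singleton holes $i,j,l$ and number $\eta>0$ such that $\rho(ijl)=o(\eta)$ and $r(H\cup I)\sim|I|\eta$ for all nonempty $I\subseteq\{i,j,l\}$.*

*Proof.* Apply (P) with $H$ first. The left side is $\sim1/\sqrt3$ and the first factor on the right is $\sim1$. Hence $\psi'\ge2\pi/3-o(1)$ for every ordering of $i,j,l$.

For this triple, write $v_a=\sin^2\beta_a$ with $\beta_1\ge\beta_2\ge\beta_3$. We have shown that $\beta_1+\beta_2\le\pi/3+o(1)$. Therefore
$$v_1+v_2+v_3\le\sin^2\beta_1+\sin^2\beta_2+\sin\beta_1\sin\beta_2\le\sin^2(\beta_1+\beta_2)+o(1)\le\tfrac34+o(1).$$
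This contradicts (3). ∎

*Proof of Proposition 5.3.* Let $L$ be $1$ or, when $\mu$ is a nonzero infinitesimal, $\log(1/|\mu|)$. Consider the change in $\log w_{ij}$ when one index moves without passing the other. Such a move can be divided into any number of moves of the same order type. By indiscernibility, the change is either $o(L)$ or infinitely larger than $L$.

Applying this to each of the two indices, we find that the weights have one of three types at scale $L$.

* **Constant:** all logarithms of weights differ by $o(L)$.
* **Star:** every finite set has a center $h$. The numbers $\log w_{hi}$ differ by $o(L)$, and they exceed all other logarithms by infinitely more than $L$.
* **Dominant:** in every finite set, one logarithm exceeds all others by infinitely more than $L$.

Indeed, if exactly one kind of move is large, the logarithm depends monotonically on one index up to $o(L)$. This gives the star or dominant type. If both kinds are large, two distinct pairs cannot differ by $O(L)$, since we could move an index belonging to just one of them.

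Suppose the type at scale $1$ is not constant. Then any four indices contain a triple with $\nu=o(1)$. For that triple, $\cos^2\theta_j=v_j+o(1)$. Acute angles with sum at least $\pi$ satisfy $\sum\cos^2\theta_j\le1$. So (3) shows that $\mu$ is infinitesimal. If $\mu\neq0$, let $L=\log(1/|\mu|)$.

**Case 1: dominant at scale $L$.** Among five indices, let $H$ be the dominant pair. Then $r(H\cup I)\sim-|I|\mu\,w(H)$, and the remaining triple has negligible mass. This contradicts Lemma 5.4.

**Case 2: star at scale $L$.** Order four indices as $h,i,j,l$, where $h$ is the center and $j$ is the center of the other three. Then $p\sim w_{hj}$ and $s\sim w_{hl}$. So the left side of (P) and the first factor on the right are positive and of size $|\mu|^{o(1)}$. On the other hand, $q=O(\mu)(w_{ij}+w_{jl})$. So the second factor has absolute value at most $|\mu|^{1-o(1)}$, contradicting (P).

**Case 3: constant at scale $L$, or $\mu=0$.** Lemma 5.4, with $H$ the center, excludes the star type at scale $1$. So the type at scale $1$ is dominant. In this case $\mu$ times any weight is negligible compared with every weight. Hence for any ordering $a,b,d,e$ of four indices we have $p\sim w_{ad}$, $q\sim w_{be}$ and $s\sim w_{ae}$.

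Name four indices so that $w_{12}$ is dominant. Since (P) is homogeneous, we may take $w_{12}=1$. Write
$$(w_{13},w_{23})=M(\cos^2\xi,\sin^2\xi),\qquad(w_{14},w_{24})=M'(\cos^2\zeta,\sin^2\zeta),\qquad w_{34}=MM'z.$$
Put $\sigma=\cos\xi+\sin\xi$ and $\tau=\cos\zeta+\sin\zeta$. Exchanging $3$ and $4$ if necessary, assume $\tau\ge\sigma>1$.

For the ordering $3,1,2,4$, inequality (P) gives
$$\frac{w_{34}}{\sqrt{(M+w_{34})(M'+w_{34})}+\sqrt{MM'}}\lesssim\sqrt{MM'}\,(1-\cos\xi)(1-\sin\zeta).$$
Since $M$, $M'$ and $w_{34}$ are infinitesimal, this forces $w_{34}=o(\min(M,M'))$. Using also the ordering $3,2,1,4$, we obtain
$$z\lesssim2(1-\cos\xi)(1-\sin\zeta),\qquad z\lesssim2(1-\sin\xi)(1-\cos\zeta).$$
In particular, $w_{34}$ is negligible compared with each of the other five weights. The orderings $1,3,2,4$ and $2,3,1,4$ then give
$$2\sigma\sin\xi\sin\zeta\,(1-\sin\zeta)\lesssim z,\qquad2\sigma\cos\xi\cos\zeta\,(1-\cos\zeta)\lesssim z.$$

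Multiply each pair of inequalities, using $2(1-\cos\xi)(1-\sin\xi)=(\sigma-1)^2$ and the same identity for $\zeta$. The result is
$$\tfrac12\sigma^2(\sigma^2-1)(\tau^2-1)(\tau-1)^2\ \lesssim\ z^2\ \lesssim\ (\sigma-1)^2(\tau-1)^2.$$
The left side is at least twice the right side, a contradiction. ∎

**Proposition 5.5.** *We have $\mu=\frac12$, and all weights $w_x$ are equal.*

*Proof.* We first locate $\mu$ up to an infinitesimal. Use four positive singleton holes, scale their weights to be $\sim1$, and take standard parts. Inequality (H) becomes $3\le2(2-\mu)$, so $0\le\mu\le\frac12$. In (P) we have
$$p=q=\frac{1-2\mu}{1+\mu},\qquad s=\frac{1-\mu}{1+2\mu}\,p,\qquad E=F=1+p.\tag{4}$$
So (P) reads $s/(2E+s)\le p^2/4E$. Since $s\le E$, this gives $s\le\frac34p^2$. But (4) gives $s\ge p^2$. Hence $p=0$, and $\delta:=\frac12-\mu$ is infinitesimal.

Next we obtain exact equality. Fix five positive indices. Let $e$ be the largest of $|\delta|$ and the numbers $|w_x/w_{x'}-1|$ for pairs among them. For any four of the indices, (3) gives $S=3-4\delta+O(e^2)$. So (H) says that each triple has
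$$\nu\ge\tfrac23-\tfrac49\delta+O(e^2).$$
The mean of $\nu$ over the four triples is exactly
$$\frac{1+2\mu}{2(1+\mu)}=\tfrac23-\tfrac29\delta+O(e^2).\tag{5}$$
Thus $\delta\ge-O(e^2)$.

On the other hand, $p$ and $q$ are $O(e)$, so (P) gives $s\le O(e^2)$ for every ordering. The mean of $s$ over orderings is the value in (4) times the mean weight. Thus $\delta\le O(e^2)$.

It follows that every $\nu$ is $\frac23+O(e^2)$. So the weights of all triples agree to relative order $e^2$. On five indices, the weights of triples determine the weights of pairs linearly. Hence $e=O(e^2)$, and so $e=0$.

Finally, take any four admissible singleton holes, with arbitrary signs. We claim that $S\ge3$ for each triple. We use a known elementary inequality: if $a\ge b\ge d>0$ and $ab+bd+da=3$, then
$$\frac1{1+a^2}+\frac1{1+b^2}+\frac1{1+d^2}\ge\frac2{1+ab}+\frac1{1+d^2}\ge\frac32.$$
The first step holds because $ab\ge1$. The second is equivalent to $a+b+d\ge3abd$, which holds because $a+b+d\ge3$ and $abd\le1$.

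For the three numbers $\sqrt{v_j/(1-v_j)}$, the sum on the left equals $\frac32$ by (3). If $S<3$, scaling these numbers up would contradict the inequality. This proves the claim.

Now (H) gives $\nu\ge\frac23$ for each triple, and (5) forces equality. As before, the weights are constant on every admissible set of size five. Hence they are all equal. ∎

*Proof of Theorem 5.1.* We may now take $w_x=1$ and $G(I)=\lambda|I|$. It remains to treat the subgroups $Z$ of type $D_3$. In Case 1 of Proposition 5.2, we have $G(Z)=2G(\alpha)-G(x)=4\lambda$. In Case 2, the equality $\phi_j=\pi/6$ reads
$$\frac{\lambda-G(Z)/6}{2\lambda-G(Z)/6}=\frac14,$$
so again $G(Z)=4\lambda$. In both cases, (1) gives $g(x,\bar x)=\kappa$.

Being standard is a first-order condition. If it failed for all the original forms, it would fail in the limit. ∎

## 6. A short triangle at infinity

We return to a single geometric action with its real-valued form. The following theorem and Theorem 5.1 together prove Theorem 1.1.

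**Theorem 6.1.** *The translation form is not standard on any $D_4$ subgroup.*

Suppose that it is. Twisting the action by conjugation in $A$, we may assume the subgroup is the standard $A(D_4)$. Let $\Lambda$ be generated by the twists of $D_4\subset D_5\subset\dots\subset D_n$. We will find two points whose distance is at most $2\pi/3$, and then show that this is impossible.

### 6.1. The upper bound

The quotient of $A(D_4)$ by its center is the pure mapping class group of a torus with three punctures [LP, So]. Parabolic subgroups correspond to curves as follows.

| Type | Curve | Image of the twist |
|---|---|---|
| $A_1$ | nonseparating curve $x$ | $T_x^2$ |
| $A_2$ | curve $\gamma$ around three punctures | a square root of $T_\gamma$ |
| $A_3$ | curve $\beta$ around two punctures | $T_\beta$ |

Disjoint curves correspond to members of a nested family.

By (M) and (L1), passing to inner products modulo $\Lambda$ changes only the constant $\kappa$. Scale so that $\lambda=1$. The lantern relation gives $t_\gamma^2=t_{\beta_1}t_{\beta_2}t_{\beta_3}$ modulo $\Lambda$. Pairing with $t_\gamma$ gives $2(3+3\kappa)=3(4+6\kappa)$, so $\kappa=-\frac12$. Hence, for disjoint curves,
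$$|t_x|^2=\tfrac32,\qquad|t_\gamma|^2=\tfrac92,\qquad|t_\beta|^2=6,$$
$$\langle t_x,t_\gamma\rangle=\tfrac32,\qquad\langle t_x,t_\beta\rangle=1,\qquad\langle t_\gamma,t_\beta\rangle=3,\qquad\langle t_x,t_{x'}\rangle=-\tfrac12.\tag{6}$$

Choose straight curves $x_1,x_2,x_3$ of slopes $0,\infty,1$ with no common point. They cut the torus into two triangles and a hexagon. Put one puncture in each region. Let $\gamma_{ij}$ be the boundary of a neighborhood of $x_i\cup x_j$. From now on we label the endpoints of a twist by its curve.

Consider the path $x_i^+,\gamma_{ij}^+,x_j^+$ in $\partial Y_\Lambda$. Choose $\beta$ disjoint from $\gamma_{ij}$. Modulo $\Lambda$ and $t_{\gamma_{ij}}$, the path $x_i^+,\beta^+,x_j^+$ has two edges of length $\pi/2$, by (6). It is a geodesic by Lemma 2.1. So the original path has angle $\pi$ at $\gamma_{ij}^+$. It is therefore a geodesic, of length
$$2\arccos(1/\sqrt3)=\arccos(-1/3).$$

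These three geodesics form a triangle of perimeter less than $2\pi$. Its spherical comparison triangle has angles $2\pi/3$. Put $Y=Y_{\langle\Lambda,t_{x_1}\rangle}$. The angle at $x_1^+$ is a distance in $\partial Y$, so the CAT(1) inequality gives
$$d_{\partial Y}(\gamma_{12}^+,\gamma_{13}^+)\le2\pi/3.\tag{7}$$

### 6.2. The lower bound

For $k\ge5$, the centralizer of $t_{D_{k-1}}$ in $A(D_k)$ is generated by $A(D_{k-1})$ and the Garside element of $A(D_k)$ [Pa, Go]. It follows that the centralizer of $\Lambda$ in $P$ is $P(D_4)\Lambda$.

Cutting the torus along $x_1$ gives a five-punctured sphere $R$. By (F2), the space $Y$ carries a geometric action of a group which, up to a finite kernel, has finite index in $\operatorname{Mod}(R)$.

For a curve $\alpha$ on $R$, let $Z_\alpha\subseteq\partial Y$ be the boundary of $\operatorname{Min}(t_\alpha)$. It is the suspension of a discrete set. Disjoint curves $\alpha$ and $\alpha'$ span a flat, with boundary circle $C_{\alpha\alpha'}$. Let $\Sigma$ be the union of these circles.

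**Lemma 6.2.** *The set $\Sigma$ is a graph with vertices $\alpha^\pm$ and edges of length $\pi/3$ or $2\pi/3$. A geodesic of length less than $\pi$ lies in $\Sigma$ if its endpoints do and it is covered by finitely many sets $Z_\alpha$.*

*Proof.* By (F2), a ray to a point of $Z_\alpha\cap Z_{\alpha'}$ stays near an orbit of the common centralizer. So for distinct curves there are three possibilities.

* If the curves are disjoint, the intersection is $C_{\alpha\alpha'}$.
* If they fill $R$, it is empty.
* Otherwise it is $\{\delta^\pm\}$, where $\delta$ is the unique curve disjoint from both.

By properness, $\delta^\pm$ lies on $C_{\alpha\alpha'}$ only if $\delta$ is $\alpha$ or $\alpha'$. Thus the circles meet only at vertices. The edge lengths follow from (6) by projecting orthogonally to $t_{x_1}$.

The same list shows that $Z_\alpha\cap Z_{\alpha'}\subseteq\Sigma$, and that $Z_\alpha\cap\Sigma$ is a union of meridians of $Z_\alpha$. Divide the given geodesic into finitely many arcs, each in one $Z_\alpha$, with consecutive arcs in different ones. The endpoints of each arc lie in $\Sigma$, and hence so does the arc. ∎

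*Proof of Theorem 6.1.* The curves $\gamma_{12}$ and $\gamma_{13}$ fill $R$. So every path in $\Sigma$ from $\gamma_{12}^+$ to $\gamma_{13}^+$ has at least three edges, and has length at least $\pi$.

There is such a path of length $4\pi/3$. Choose an arc through the hexagonal region joining the two sides of $x_1$. Let $\gamma$ be the boundary of a neighborhood of this arc and $x_1$. In the annulus obtained by cutting along $x_1$, the arc and $x_2$ separate one puncture from the other two. So some curve $\beta$ is disjoint from $\gamma$ and $\gamma_{12}$. Likewise some $\beta'$ is disjoint from $\gamma$ and $\gamma_{13}$. By (6), each edge of the embedded path
$$\gamma_{12}^+,\ \beta^+,\ \gamma^+,\ \beta'^+,\ \gamma_{13}^+$$
has length $\pi/3$.

Let $\sigma$ be the geodesic given by (7). Its union with this path contains an embedded circle of length at most $2\pi$. By (F3), the space $\partial Y$ has dimension at most one, so it is locally a tree. The circle is therefore a closed local geodesic. Hence it has length exactly $2\pi$, is isometrically embedded, and contains $\sigma$.

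In a proper CAT(0) space, a round sphere at infinity that bounds no hemisphere is the boundary of a flat [Le, Proposition 2.1]. So our circle bounds a flat plane in $Y$. This plane is a top-dimensional quasiflat in $\operatorname{Mod}(R)$.

By [BHS, Theorem A], such a quasiflat is at finite Hausdorff distance from a finite union of standard orthants. Each of these lies in a bounded neighborhood of the stabilizer of a curve. Thus the plane lies in a bounded neighborhood of finitely many sets $\operatorname{Min}(t_\alpha)$. By convexity of distance, its boundary is covered by the corresponding sets $Z_\alpha$.

Lemma 6.2 now places $\sigma$ in $\Sigma$. So $\sigma$ has length at least $\pi$, contradicting (7). ∎
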